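\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
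\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[L\'epingle's inequality in several parameters]{L\'epingle's inequality in several parameters, extrapolation from the end-point, and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove L\'epingle's variational inequality for martingales with any number of parameters. For commuting filtrations, $r>2$ and $1<p<\infty$, the $r$-variation over all families of disjoint boxes in the parameter space is bounded on $L^p$. In particular, so is the $r$-variation over all increasing sequences of multi-indices. The main step is an end-point estimate for bounded martingales with values in a space of finite $r$-variation. Extrapolation turns it into weighted and vector-valued inequalities, which allow us to add one parameter at a time. As applications we obtain variational estimates with product Muckenhoupt weights for averages over rectangles and for truncated tensor products of singular integrals, and a variational form of the Dunford--Zygmund ergodic theorem for commuting transformations.
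\end{abstract}

\maketitle

\section{Introduction}

L\'epingle \cite{Lep} proved the following quantitative form of the martingale convergence theorem. If $E_k$ are the conditional expectations of a filtration, $r>2$ and $1<p<\infty$, then
\begin{equation}\label{eq:Lep}
\Big\|\sup_{k^0\le k^1\le\dots\le k^J}\Big(\sum_{j=1}^J|E_{k^j}f-E_{k^{j-1}}f|^r\Big)^{\frac1r}\Big\|_{L^p}\lesssim\|f\|_{L^p}.
\end{equation}
Bourgain \cite{Bou} brought this inequality into ergodic theory. It is the source of the variational estimates for averages and singular integrals in \cite{JKRW,CJRW,JRW2,JSW}, and weighted versions can be found in \cite{MTX,KZK,ZK}.

Suppose now that $k=(k_1,\dots,k_N)$ and $E_k=E^1_{k_1}\cdots E^N_{k_N}$, where the factors come from $N$ filtrations whose conditional expectations commute. The maximal inequality in this setting is due to Cairoli \cite{Cai}, and the regularity of two-parameter trajectories was studied by Bakry \cite{Bak}. The quantitative theory has been based on oscillation inequalities; see Jones, Rosenblatt and Wierdl \cite{JRW1}, Mirek, Szarek and Wright \cite{MSW}, and Bourgain, Mirek, Stein and Wright \cite{BMSW}. There the increasing sequence of reference indices is fixed in advance. In \eqref{eq:Lep} it may depend on the point. To our knowledge it has been open whether \eqref{eq:Lep}, with the coordinatewise order, holds for any finite $r$ when $N\ge2$, even for two dyadic filtrations. The main goal of this paper is to prove it for all $N$ and all $r>2$.

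We shall control a larger quantity. Let $\mathbb I\subset\R$ and $F\colon\mathbb I^N\to\C$, and set $F(t)=0$ if some coordinate of $t$ is $-\infty$. For a box $R=\prod_\nu(s_\nu,t_\nu]$ with $s_\nu<t_\nu$ in $\mathbb I\cup\{-\infty\}$, let $\Delta_RF$ be the mixed increment of $F$, that is, the alternating sum of its values at the $2^N$ vertices. Define
\[
V^r(F)=\sup_{\cR}\Big(\sum_{R\in\cR}|\Delta_RF|^r\Big)^{\frac1r},
\]
where $\cR$ runs over all finite families of pairwise disjoint boxes. Apart from the inclusion of unbounded boxes, this is the controlled variation of Friz and Victoir \cite{FV}. Note that $F(t)=\Delta_{(-\infty,t]}F$, and that $(-\infty,t]\setminus(-\infty,s]$ is a disjoint union of at most $N$ boxes when $s\le t$. Hence $\sup|F|\le V^r(F)$ and
\begin{equation}\label{eq:chain}
\sup_{t^0\le\dots\le t^J}\Big(\sum_{j=1}^J|F(t^j)-F(t^{j-1})|^r\Big)^{\frac1r}\le N\,V^r(F).
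\end{equation}

\begin{Theorem}\label{thm:main}
Let $(\cF^\nu_j)_{j\in\Z}$, $1\le\nu\le N$, be filtrations on a probability space whose conditional expectations $E^\nu_j$ all commute. If $2<r<\infty$ and $1<p<\infty$, then
\[
\big\|V^r(E_kf:k\in\Z^N)\big\|_{L^p}\le C_{N,p,r}\|f\|_{L^p}.
\]
In particular, \eqref{eq:Lep} holds with the supremum taken over all coordinatewise increasing sequences in $\Z^N$.
\end{Theorem}

This is a particular case of Theorem \ref{thm:general}, which is weighted and vector-valued. The restriction $r>2$ is needed already for $N=1$, see \cite{Qian}. Commutation cannot be omitted either (Remark \ref{rem:commute}).

Unlike maximal inequalities for positive operators, variational inequalities cannot simply be iterated. Partial Fourier sums satisfy them, even with weights \cite{OSTTW,DL}, and yet rectangular partial sums in two variables may diverge \cite{Fef}. The vector-valued L\'epingle inequality of Pisier and Xu \cite{PX} does not apply either, because spaces of finite $r$-variation have no finite martingale cotype.

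Our plan has a parallel in the work of Li, Martell, Martikainen, Ombrosi and Vuorinen \cite{LMMOV}. They showed that multilinear extrapolation may start or finish at infinite exponents, and they used the resulting vector-valued inequalities in one variable to estimate tensor products. We likewise prove a one-parameter estimate for $L^\infty$ data, extrapolate it, and, following them, use the vector-valued consequence to absorb the other parameters. Since our filtrations are arbitrary, we do not invoke their theorem for the extrapolation step. We use instead the stopping time methods of Burkholder and Gundy \cite{BG} and Davis \cite{Dav}.

The new ingredient is the end-point estimate itself, proved in Section \ref{sec:extrap}. We regard the $N$-parameter process as a martingale in the last parameter whose values are arrays indexed by the other ones. At each stopping time we choose a grid on which the current array is well resolved. The part of the next increment that the grid detects is controlled by Burkholder's inequality. The part hidden inside the cells is shown to contribute to the variation of the terminal array, which is known by induction. The induction is carried out in Section \ref{sec:mart}.

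Section \ref{sec:apps} contains the applications. We obtain variational estimates with product $A_p$ weights for averages over rectangles and for truncations of operators such as the double Hilbert transform. We also prove that
\[
\Big\|V^r\Big(\frac1{n_1\cdots n_N}\sum_{m_1=0}^{n_1-1}\cdots\sum_{m_N=0}^{n_N-1}f\circ T_1^{m_1}\cdots T_N^{m_N}:\ n_1,\dots,n_N\ge1\Big)\Big\|_{L^p}\lesssim\|f\|_{L^p}
\]
for commuting measure-preserving transformations $T_\nu$. We do not treat jump inequalities at $r=2$ or weak-type estimates near $L^1$.

\section{End-point extrapolation for array-valued martingales}\label{sec:extrap}

In this section an \emph{interval} is a finite non-empty interval of integers, and a \emph{box} is a product of intervals. Fix a box $\K=\K_1\times\dots\times\K_D$ with $D\ge1$. For $a,b\in\R^\K$ and $S\subset\K$ write $a(S)=\sum_{k\in S}a_k$ and $\langle a,b\rangle=\sum_ka_kb_k$. Define the norms
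\[
\|a\|_{v_r}=\max_{\cR}\Big(\sum_{R\in\cR}|a(R)|^r\Big)^{\frac1r},
\qquad
W_n(a)=\max_{\#\cR\le n}\sum_{R\in\cR}|a(R)|,
\]
where $\cR$ runs over families of pairwise disjoint boxes in $\K$. The norm $\|a\|_{v_r}$ is non-increasing in $r$, and it does not increase when $a$ is multiplied by the indicator of a box. Moreover,
\begin{equation}\label{eq:W}
W_n(a)\le n^{1-\frac1r}\|a\|_{v_r},
\qquad
\|a\|_{v_r}\le\sum_{j\ge0}2^{-j(1-\frac1r)}W_{2^j}(a).
\end{equation}
The first bound is H\"older's inequality. For the second, arrange the numbers $|a(R)|$ in decreasing order. Those in positions $2^j\le i<2^{j+1}$ are at most $2^{-j}W_{2^j}(a)$.

Let $(\cF_l)_{l=0}^L$ be a filtration on a probability space, with conditional expectations $E_l$, and put $Mg=\max_lE_l|g|$. Let $F=(F_l)_{l=0}^L$ be a martingale with values in $\R^\K$. Its differences $dF_0=F_0$ and $dF_l=F_l-F_{l-1}$ form a random array $dF$ on the $(D+1)$-dimensional box $\K\times\{0,\dots,L\}$. Fix $2<r<\rho<\infty$ and set
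\[
\cV(F)=\|dF\|_{v_\rho},
\qquad
\cA(F)=\max_l\|F_l\|_{v_r}+\Big(\sum_l\|dF_l\|_{v_r}^2\Big)^{\frac12}.
\]
Thus $\cV$ is a variation in $D+1$ parameters, while $\cA$ involves only variations in $D$ parameters. Implicit constants in this section depend only on $D$, $r$ and $\rho$.

\begin{Theorem}\label{thm:weighted}
For every martingale $F$ with values in $\R^\K$ and every measurable $g\ge0$,
\[
\E[\cV(F)\,g]\lesssim\E[\cA(F)\,Mg].
\]
\end{Theorem}

\subsection{The end-point estimate}

We shall deduce Theorem \ref{thm:weighted} from the following special case.

\begin{Theorem}\label{thm:endpoint}
If $F_0=0$ and $\cA(F)\le1$ almost surely, then $\E\,\cV(F)\lesssim1$.
\end{Theorem}

We need three deterministic lemmas. A \emph{partition} of an interval always means a partition into intervals, which we call cells.

\begin{Lemma}\label{lem:thin}
Let $\|a\|_{v_r}\le1$, $n\ge1$ and $1\le\nu\le D$. Call an interval $I\subset\K_\nu$ \emph{thin} if $|a(R)|\le1/n$ for every box $R\subset\K$ whose $\nu$-th side is contained in $I$. Then $\K_\nu$ has a partition with at most $2n^r+1$ cells, each of which is thin or a singleton.
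\end{Lemma}

\begin{proof}
Remove from $\K_\nu$ its longest thin initial segment, if there is one, and then remove the next point as a singleton. Repeat with what is left. The points removed in a completed round form an interval that is not thin. This interval contains the $\nu$-th side of a box $R$ with $|a(R)|>1/n$. Boxes from different rounds are disjoint, so at most $n^r$ rounds are completed.
\end{proof}

The next lemma is a Rademacher--Menshov decomposition that can be updated without ever merging cells. The construction is that of insertion in a 2--3 tree \cite{AHU}.

\begin{Lemma}\label{lem:tree}
Let $\cP_1,\dots,\cP_u$ be partitions of an interval $I$, each refining the preceding one and having at most $2^H$ cells. There are partitions $\cP_i^h$ of $I$, $0\le h\le H$, with $\cP_i^0=\cP_i$ and the following properties.
\begin{enumerate}
\item[(a)] $\cP_i^h$ is determined by $\cP_1,\dots,\cP_i$.
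\item[(b)] $\cP_{i+1}^h$ refines $\cP_i^h$.
\item[(c)] Every interval that is a union of cells of $\cP_i$ is a disjoint union of cells of $\cP_i^0,\dots,\cP_i^H$, with at most four cells from each of these partitions.
\end{enumerate}
\end{Lemma}

\begin{proof}
Set $\cP_0^h=\{I\}$ for all $h$. We proceed by induction on $i$, and for fixed $i$ on $h$, maintaining the following property: either $\cP_i^h=\cP_i^{h+1}=\{I\}$, or every cell of $\cP_i^{h+1}$ is a union of two or three cells of $\cP_i^h$.

Suppose that $\cP_i^h$ has been defined and refines $\cP_{i-1}^h$. If $\cP_i^h=\{I\}$, then also $\cP_{i-1}^{h+1}=\{I\}$, and we set $\cP_i^{h+1}=\{I\}$. Otherwise each cell of $\cP_{i-1}^{h+1}$ is a union of at least two cells of $\cP_i^h$. Group these from left to right in pairs, the last group being a triple if necessary. The groups are the cells of $\cP_i^{h+1}$. This gives (a) and (b). The number of cells is at least halved at each level until it equals one, so $\cP_i^H=\{I\}$.

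For (c), let the interval $J$ be a union of cells of $\cP_i^h$, with $h<H$. The cells of $\cP_i^{h+1}$ contained in $J$ form an interval $J'$, possibly empty. At most two other cells of $\cP_i^{h+1}$ meet $J$, and each meets it in at most two cells of $\cP_i^h$. Thus $J\setminus J'$ consists of at most four cells of $\cP_i^h$. Continue with $J'$ at level $h+1$.
\end{proof}

The third lemma uses the heavy path decomposition of a tree \cite{ST}.

\begin{Lemma}\label{lem:nested}
Let $\cL$ be a family of at most $n$ boxes in $\K$, any two of which are nested or disjoint. Let $\sigma$ be a linear combination of their indicators such that $|\sigma|\le1$ on $\K$. Then
\[
|\langle a,\sigma\rangle|\lesssim n^{1-\frac1r}\log(2n)\,\|a\|_{v_r}.
\]
\end{Lemma}

\begin{proof}
The children of $B\in\cL$ are the maximal members of $\cL$ strictly contained in $B$. Let $B^\circ$ be $B$ with its children removed. The sets $B^\circ$ partition $\bigcup\cL$, and $\sigma$ is constant on each of them. Hence $|\langle a,\sigma\rangle|\le\sum_B|a(B^\circ)|$.

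Among the children of $B$ choose one, $B^+$, that contains the largest number of members of $\cL$, and call the others \emph{light}. Put $B^+=\emptyset$ if $B$ has no children. Then
\begin{equation}\label{eq:light}
\sum_B|a(B^\circ)|\le\sum_B|a(B\setminus B^+)|+\sum_{B\text{ light}}|a(B)|.
\end{equation}
Let the rank of $B$ be the number of light boxes containing it, with $B$ itself counted if it is light. A light box contains at most half as many members of $\cL$ as the box of which it is a child. So all ranks are at most $\log_2n$.

Light boxes of equal rank are disjoint. The sets $B\setminus B^+$ with $B$ of a given rank are also disjoint, since $B'\subsetneq B$ and equality of the ranks force $B'\subset B^+$. Each set $B\setminus B^+$ is a disjoint union of at most $2D$ boxes. Therefore each rank contributes at most $W_{2Dn}(a)+W_n(a)$ to the right-hand side of \eqref{eq:light}, and \eqref{eq:W} completes the proof.
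\end{proof}

We can now prove the estimate that replaces martingale cotype.

\begin{Proposition}\label{prop:key}
Let $F$ be as in Theorem \ref{thm:endpoint}, and let $0\le\tau_0\le\dots\le\tau_u\le L$ be stopping times. If $u,m\ge1$ and $n=um$, then
\[
\E\sum_{i=1}^uW_m(F_{\tau_i}-F_{\tau_{i-1}})\lesssim n^{1-\frac1r}\big(\log(2n)\big)^{D+1}.
\]
\end{Proposition}

\begin{proof}
Write $X_i=F_{\tau_i}-F_{\tau_{i-1}}$, and let $\cR_i$ be a family of at most $m$ disjoint boxes that attains $W_m(X_i)$. All choices in this proof are among finitely many objects and are made by fixed rules. In particular $\cR_i$ is $\cF_{\tau_i}$-measurable.

\medskip
\noindent\textbf{Step 1:} Construction of the grids.

Set $\cP_0^\nu=\{\K_\nu\}$ and $\cR_0=\emptyset$. For $1\le i\le u$, obtain $\cP_i^\nu$ from $\cP_{i-1}^\nu$ by adding two kinds of cuts: those of the partition given by Lemma \ref{lem:thin} for $a=F_{\tau_{i-1}}$, and those at both ends of the $\nu$-th side of each box in $\cR_{i-1}$. Every cell of $\cP_i^\nu$ is then a singleton or thin for $F_{\tau_{i-1}}$. The number of cells is at most $1+u(2n^r+2m)\le5n^{r+1}$.

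Apply Lemma \ref{lem:tree} with $H=\lceil\log_2(5n^{r+1})\rceil$ to get partitions $\cP_i^{\nu,j}$, $0\le j\le H$. For $h\in\{0,\dots,H\}^D$, let $\cG_i^h$ be the partition of $\K$ into the boxes whose $\nu$-th side belongs to $\cP_i^{\nu,h_\nu}$ for every $\nu$. Then $\cG_i^h$ is $\cF_{\tau_{i-1}}$-measurable, and $\cG_{i+1}^h$ refines $\cG_i^h$.

Let $I$ be the $\nu$-th side of a box $R\in\cR_i$. Split the union of the cells of $\cP_i^\nu$ contained in $I$ as in Lemma \ref{lem:tree}(c). The rest of $I$ consists of at most two intervals $I\cap c\subsetneq c$ with $c\in\cP_i^\nu$, and we assign level $0$ to them. Such a cell $c$ is not a singleton, so it is thin.

Taking products, we split $R$ into disjoint boxes, called \emph{pieces}. Each piece $Q$ has a level $h\in\{0,\dots,H\}^D$ and lies in a unique box $\widehat Q\in\cG_i^h$. Each $R$ has at most $6^D$ pieces of any given level. If $Q\ne\widehat Q$, then one side of $\widehat Q$ is thin, and so
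\begin{equation}\label{eq:small}
|F_{\tau_{i-1}}(Q)|\le\frac1n,\qquad|F_{\tau_{i-1}}(\widehat Q)|\le\frac1n.
\end{equation}

There are $(H+1)^D\lesssim(\log(2n))^D$ levels. We fix one of them and write $\cG_i=\cG_i^h$. It suffices to prove that
\begin{equation}\label{eq:level}
\E\sum_{i=1}^u\sum_Q|X_i(Q)|\lesssim n^{1-\frac1r}\log(2n),
\end{equation}
where $Q$ runs over the pieces of level $h$ of the boxes in $\cR_i$. This double sum has at most $6^Dn$ terms.

\medskip
\noindent\textbf{Step 2:} The pieces with $Q=\widehat Q$.

For a fixed box $P$, the event $\{P\in\cG_i\}\cap\{\tau_{i-1}<l\le\tau_i\}$ belongs to $\cF_{l-1}$. Hence $\one_{\{P\in\cG_i\}}X_i(P)$ is a sum of martingale differences. We apply Burkholder's inequality to it, sum over $P$, and use Minkowski's inequality in $\ell^{r/2}$:
\[
\E\sum_{P\in\cG_i}|X_i(P)|^r
\lesssim\E\sum_{P\in\cG_i}\Big(\sum_{\tau_{i-1}<l\le\tau_i}|dF_l(P)|^2\Big)^{\frac r2}
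\le\E\Big(\sum_{\tau_{i-1}<l\le\tau_i}\|dF_l\|_{v_r}^2\Big)^{\frac r2}.
\]
Since $r>2$ and $\cA(F)\le1$, the sum over $i$ of the last expression is at most $1$. By H\"older's inequality, every random set $\mathcal S$ of at most $6^Dn$ pairs $(i,P)$ with $P\in\cG_i$ satisfies
\begin{equation}\label{eq:visible}
\E\sum_{(i,P)\in\mathcal S}|X_i(P)|\lesssim n^{1-\frac1r}.
\end{equation}
No adaptedness of $\mathcal S$ is needed here. This bounds the terms of \eqref{eq:level} with $Q=\widehat Q$.

\medskip
\noindent\textbf{Step 3:} The pieces with $Q\ne\widehat Q$.

Let $\cQ_i$ be the family of these pieces at stage $i$, and let $\widehat\cQ_i=\{\widehat Q:Q\in\cQ_i\}$. We first observe that
\begin{equation}\label{eq:union}
\text{if $j<i$, every box in $\cQ_j\cup\widehat\cQ_j$ is a union of boxes of $\cG_i$.}
\end{equation}
Indeed, there are two possibilities for the $\nu$-th side of such a box. It may be a cell of $\cP_j^{\nu,h_\nu}$, and then Lemma \ref{lem:tree}(b) applies. Otherwise $h_\nu=0$, and it is the intersection of a cell of $\cP_j^\nu$ with a side of a box in $\cR_j$. In that case it is a union of cells of $\cP_{j+1}^\nu$ by construction, and hence of cells of $\cP_i^\nu$.

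Set $\cL=\bigcup_i(\cQ_i\cup\widehat\cQ_i)$. Two boxes of $\cL$ from the same stage are nested or disjoint by construction. The same holds for different stages by \eqref{eq:union}, since each box of stage $i$ lies in a box of $\cG_i$. Also $\#\cL\le2\cdot6^Dn$.

We define arrays $\sigma_i$ with values in $\{-1,0,1\}$, starting from $\sigma_0=0$. To obtain $\sigma_i$ from $\sigma_{i-1}$, first replace its values by $0$ on every $P\in\widehat\cQ_i$, and then put the value $\sgn F_{\tau_i}(Q)$ on every $Q\in\cQ_i$. The array $\sigma_i$ is $\cF_{\tau_i}$-measurable. By \eqref{eq:union}, $\sigma_{i-1}$ has a constant value $c_{i,P}$ on each $P\in\cG_i$. Thus
\begin{equation}\label{eq:update}
\sigma_i-\sigma_{i-1}=\sum_{Q\in\cQ_i}\sgn\big(F_{\tau_i}(Q)\big)\one_Q-\sum_{P\in\widehat\cQ_i}c_{i,P}\one_P.
\end{equation}
Pairing with $F_{\tau_i}$ and using \eqref{eq:small}, we obtain
\begin{equation}\label{eq:gain}
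\sum_{Q\in\cQ_i}|X_i(Q)|\le\langle F_{\tau_i},\sigma_i-\sigma_{i-1}\rangle+\sum_{P\in\widehat\cQ_i}|X_i(P)|+\frac{2\,\#\cQ_i}n.
\end{equation}

Now sum \eqref{eq:gain} over $i$ and take expectations. The last terms add up to at most $2\cdot6^D$, and the middle terms are controlled by \eqref{eq:visible}. For the first terms, optional stopping gives
\[
\sum_{i=1}^u\E\langle F_{\tau_i},\sigma_i-\sigma_{i-1}\rangle
=\sum_{i=1}^u\E\langle F_L,\sigma_i-\sigma_{i-1}\rangle
=\E\langle F_L,\sigma_u\rangle.
\]
By \eqref{eq:update}, $\sigma_u$ is a linear combination of indicators of boxes in $\cL$. Since $|\sigma_u|\le1$ and $\|F_L\|_{v_r}\le1$, Lemma \ref{lem:nested} shows that $|\langle F_L,\sigma_u\rangle|\lesssim n^{1-1/r}\log(2n)$. This proves \eqref{eq:level}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:endpoint}]
Fix exponents $r<q<s<\rho$. The bound in Proposition \ref{prop:key} is $\lesssim(um)^{1-1/q}$. We use it with $m=2^j$ in the second inequality of \eqref{eq:W}, with $s$ in place of $r$. Since $\sum_j2^{j(1/s-1/q)}<\infty$, we get
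\begin{equation}\label{eq:cotype}
\E\sum_{i=1}^u\|F_{\tau_i}-F_{\tau_{i-1}}\|_{v_s}\lesssim u^{1-\frac1q}
\end{equation}
for all stopping times $\tau_0\le\dots\le\tau_u\le L$.

Next we pass from stopping times to arbitrary times by the usual jump counting argument \cite{Lep,PX}. Given $\lambda>0$, let $\pi_0=0$ and
\[
\pi_i=\min\{l>\pi_{i-1}:\|F_l-F_{\pi_{i-1}}\|_{v_s}>\lambda/2\},
\]
with $\min\emptyset=\infty$. Let $\cN_\lambda$ be the number of $i\ge1$ with $\pi_i\le L$. Taking $\tau_i=\min(\pi_i,L)$ in \eqref{eq:cotype} gives $\Prob(\cN_\lambda\ge u)\lesssim\lambda^{-1}u^{-1/q}$. Consequently
\[
\E\,\cN_\lambda^{1/s}\lesssim\int_0^\infty\min\{1,\lambda^{-1}t^{-s/q}\}\,dt\lesssim\lambda^{-q/s}.
\]
If $l<l'$ and $\|F_{l'}-F_l\|_{v_s}>\lambda$, then $(l,l']$ contains some $\pi_i$. Moreover, every increment of $F$ has $v_s$ norm at most $2$. Therefore
\[
Y:=\max_{l_0<\dots<l_J}\Big(\sum_{i=1}^J\|F_{l_i}-F_{l_{i-1}}\|_{v_s}^s\Big)^{\frac1s}\le\sum_{j\ge0}2^{1-j}\cN_{2^{-j}}^{1/s},
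\]
and so $\E Y\lesssim\sum_j2^{-j(1-q/s)}\lesssim1$.

It remains to show that $\cV(F)\lesssim Y$. As $dF_0=0$, we may work in $\K\times\{1,\dots,L\}$. Take at most $n$ disjoint boxes $R\times I$ there. Cut $\{1,\dots,L\}$ at the ends of all the intervals $I$, and apply Lemma \ref{lem:tree} to this single partition. There are $\lesssim\log(2n)$ levels. Splitting each $I$ as in part (c), we get at each level at most $4n$ disjoint boxes $R\times c$, with $c$ in one partition. For a fixed cell $c$ the corresponding boxes $R$ are disjoint. Hence at each level
\[
\sum_{R\times c}|dF(R\times c)|\le(4n)^{1-\frac1s}\Big(\sum_c\Big\|\sum_{l\in c}dF_l\Big\|_{v_s}^s\Big)^{\frac1s}\le(4n)^{1-\frac1s}Y.
\]
Thus $W_n(dF)\lesssim n^{1-1/s}\log(2n)\,Y$. Since $s<\rho$, \eqref{eq:W} gives $\|dF\|_{v_\rho}\lesssim Y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weighted}}

We write $\|\cdot\|$ for the $v_r$ norm on $\R^\K$. Both $\cV$ and $\cA$ are pointwise seminorms, with $\cV(F)\le\sum_l\|dF_l\|$ and $\cA(F)\le2\sum_l\|dF_l\|$.

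\medskip
\noindent\textbf{Step 1:} If $F_0=0$, then $\E\,\cV(F)\lesssim\E\,\cA(F)$.

We use Davis' decomposition \cite{Dav}. Let $\delta_l=\max_{j\le l}\|dF_j\|$. For $l\ge1$ put
\[
z_l=dF_l\,\one_{\{\|dF_l\|>2\delta_{l-1}\}},\qquad dB_l=z_l-E_{l-1}z_l,\qquad dG_l=dF_l-dB_l,
\]
and let $B_0=G_0=0$. Then $\|z_l\|\le2(\delta_l-\delta_{l-1})$ and $\|dG_l\|\le4\delta_{l-1}$. In particular $\E\sum_l\|dB_l\|\le4\,\E\,\cA(F)$. It follows that $\E\,\cV(B)+\E\,\cA(G)\lesssim\E\,\cA(F)$.

Let $\cA_l$ be the value of $\cA$ on the martingale $G$ stopped at time $l$, and put $\Pi_l=\cA_{l-1}+8\delta_{l-1}$. This process is predictable and non-decreasing, and $\cA_l\le\Pi_l$. For $n\in\Z$ define a martingale $G^n$ by $G_0^n=0$ and
\[
dG_l^n=\one_{\{2^{n-1}<\Pi_l\le2^n\}}\,dG_l.
\]
Then $G=\sum_nG^n$. The times selected by the indicator form an interval, so $\cA(G^n)\le2^{n+1}$.

Let $\Omega_{n,t}\in\cF_t$ be the event that $t+1$ is the first $l$ with $\Pi_l>2^{n-1}$. On this event $G_l^n=0$ for $l\le t$. Hence $G^n$ is still a martingale after conditioning on $\Omega_{n,t}$, and Theorem \ref{thm:endpoint} gives $\E[\cV(G^n)\one_{\Omega_{n,t}}]\lesssim2^n\Prob(\Omega_{n,t})$. Outside $\bigcup_t\Omega_{n,t}$ we have $G^n=0$. Therefore
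\[
\E\,\cV(G)\lesssim\sum_{n\in\Z}2^n\Prob(\Pi_L>2^{n-1})\lesssim\E\,\Pi_L\lesssim\E\,\cA(F).
\]

\medskip
\noindent\textbf{Step 2:} The general case.

By approximation we may assume that $g$ and $1/g$ are bounded. Let $g_l=E_lg$, $T_0=0$ and $T_{j+1}=\min\{l>T_j:g_l>2g_{T_j}\}$. Terms with $T_j=\infty$ are understood to be zero. The values $g_{T_j}$ at least double at each step, so $\sum_jg_{T_j}\le2Mg$.

Let $F^j$ be the martingale with differences $\one_{\{T_j<l\le T_{j+1}\}}dF_l$. It satisfies $\cA(F^j)\le2\cA(F)$. Let $Y_l^j$ be the $v_\rho$ norm of the restriction of $dF$ to the times $t\le l$ with $T_j<t<T_{j+1}$. Then $Y_L^j\le\cV(F^j)$ and
\[
\cV(F)\le\sum_j\big(\|dF_{T_j}\|+Y_L^j\big).
\]
The process $Y^j$ is adapted, non-decreasing and zero at time $0$. It increases only at times $T_j<l<T_{j+1}$, and at those times $g_l\le2g_{T_j}$. Hence
\[
\E[Y_L^jg]=\sum_{l=1}^L\E[(Y_l^j-Y_{l-1}^j)g_l]\le2\,\E[\cV(F^j)g_{T_j}]\lesssim\E[\cA(F)g_{T_j}].
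\]
In the last inequality we applied Step 1 to the martingale $g_{T_j}F^j$. We also have
\[
\E[\|dF_{T_j}\|g]=\E[\|dF_{T_j}\|g_{T_j}]\le\E[\cA(F)g_{T_j}].
\]
Summing over $j$ completes the proof. \qed

\section{Multi-parameter martingales}\label{sec:mart}

Let $(\cF_l^\nu)_{l\in\Z}$, $1\le\nu\le N$, be filtrations on a measure space $(\Omega,\mu)$. We assume that $\mu$ is $\sigma$-finite on each $\cF_l^\nu$ and that the conditional expectations $E_l^\nu$ commute. Write $M^\nu f=\sup_lE_l^\nu|f|$. For a weight $w$, the norm of a sequence $\{f_j\}$ in $L^p(w;\ell^2)$ is the $L^p(w\,d\mu)$ norm of $(\sum_j|f_j|^2)^{1/2}$.

\begin{Theorem}\label{thm:general}
Let $1<p<\infty$ and $0<w<\infty$. Assume that, for each $\nu$:
\begin{enumerate}
\item[(i)] $M^\nu$, acting on each coordinate, is bounded on $L^p(w;\ell^2)$ and on $L^{p'}(w^{1-p'};\ell^2)$;
\item[(ii)] $\|\{E_l^\nu f_j-E_{l-1}^\nu f_j\}_{j,l}\|_{L^p(w;\ell^2)}\lesssim\|\{f_j\}_j\|_{L^p(w;\ell^2)}$.
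\end{enumerate}
Then for every $2<r<\infty$ and all $f_j\in L^p(\mu)$,
\[
\big\|\{V^r(E_kf_j:k\in\Z^N)\}_j\big\|_{L^p(w;\ell^2)}\lesssim\|\{f_j\}_j\|_{L^p(w;\ell^2)}.
\]
The constant depends only on $N$, $r$ and the constants in \textup{(i)} and \textup{(ii)}.
\end{Theorem}

\begin{proof}
We may assume that the $f_j$ are real. By monotone convergence and relabelling, we may restrict $k$ to $\{0,\dots,L\}^N$. Put $d_0^\nu=E_0^\nu$ and $d_l^\nu=E_l^\nu-E_{l-1}^\nu$ for $l\ge1$. The variation to be estimated is then
\[
\mathsf V_N^rf:=\big\|(d_{k_1}^1\cdots d_{k_N}^Nf)_k\big\|_{v_r}.
\]
We argue by induction on $N$, for all $r>2$ at once. The induction starts from the trivial case $\mathsf V_0^rf=|f|$.

Fix $2<r_0<r$. Let $\K=\{0,\dots,L\}^{N-1}$, or a single point if $N=1$. Consider the $\R^\K$-valued martingales
\[
F_l^j=E_l^N\big[(d_{k_1}^1\cdots d_{k_{N-1}}^{N-1}f_j)_{k\in\K}\big].
\]
They satisfy $\|dF^j\|_{v_r}=\mathsf V_N^rf_j$. By Jensen's inequality and by commutation, respectively,
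\[
\max_l\|F_l^j\|_{v_{r_0}}\le M^N(\mathsf V_{N-1}^{r_0}f_j),
\qquad
\|dF_l^j\|_{v_{r_0}}=\mathsf V_{N-1}^{r_0}(d_l^Nf_j).
\]
Partition $\Omega$ into countably many sets of $\cF_0^N$ of finite measure. On each of them apply Theorem \ref{thm:weighted} with the exponents $r_0<r$. For all $g_j\ge0$ we obtain
\[
\sum_j\int\mathsf V_N^rf_j\,g_j\,d\mu
\lesssim\sum_j\int\Big[M^N(\mathsf V_{N-1}^{r_0}f_j)+\Big(\sum_l\mathsf V_{N-1}^{r_0}(d_l^Nf_j)^2\Big)^{\frac12}\Big]M^Ng_j\,d\mu.
\]
Take the supremum over $\{g_j\}$ in the unit ball of $L^{p'}(w^{1-p'};\ell^2)$ and use (i). This gives
\[
\|\{\mathsf V_N^rf_j\}_j\|_{L^p(w;\ell^2)}
\lesssim\|\{\mathsf V_{N-1}^{r_0}f_j\}_j\|_{L^p(w;\ell^2)}+\|\{\mathsf V_{N-1}^{r_0}(d_l^Nf_j)\}_{j,l}\|_{L^p(w;\ell^2)}.
\]
We apply the induction hypothesis to both sequences. Then we use (ii) for the terms with $l\ge1$ and (i) for those with $l=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
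For $w=1$, hypothesis (i) is the $\ell^2$-valued Doob inequality and (ii) is Burkholder's square function inequality for Hilbert space valued martingales. Both hold for every filtration, with constants depending only on $p$; see \cite[Chapters 3 and 4]{HNVW}. The last assertion follows from \eqref{eq:chain}.
\end{proof}

\begin{Remark}\label{rem:commute}
The maximal inequality for $E_l^2E_k^1f$ holds for any two filtrations, by iterating Doob's inequality. Theorem \ref{thm:main} does not. Let $\kappa$ be uniformly distributed on $\{1,\dots,2^L\}$. Let $\cF_k^1$ be generated by $\min(\kappa,k+1)$, and let $\cF_l^2$ be generated by the dyadic block of length $2^{L-l}$ containing $\kappa$. For $f=\one_{\{\kappa\le2^{L-1}\}}$ and $1\le k\le2^{L-1}$ we have
\[
E_l^2E_k^1f=c_k+(1-c_k)\,\Prob(\kappa\le k\mid\cF_l^2),
\qquad c_k=\frac{2^{L-1}-k}{2^L-k}\le\frac12.
\]
Suppose that $\kappa\le2^{L-1}$. For $2\le l\le L$, let $k_l$ be the last point in the left half of the block of length $2^{L-l+1}$ containing $\kappa$. Between times $l-1$ and $l$, the conditional probability with $k=k_l$ moves from $\frac12$ to $0$ or $1$. So each of the disjoint boxes $(-\infty,k_l]\times(l-1,l]$ carries an increment of size at least $\frac14$. Thus $V^r\ge\frac14(L-1)^{1/r}$ with probability at least $\frac12$.
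\end{Remark}

\section{Tensor products of averages and singular integrals, and ergodic averages}\label{sec:apps}

Write $\R^d=\R^{d_1}\times\dots\times\R^{d_N}$. A rectangle is a product of cubes, one in each factor. The product Muckenhoupt class $A_p^*$ is defined by the usual $A_p$ condition, with rectangles in place of cubes. We use two standard facts; see \cite[Chapter IV]{GR} and \cite[Chapter 3]{CMP}.
\begin{itemize}
\item If $w\in A_2^*$, then almost all its restrictions to a single factor $\R^{d_\nu}$ belong to $A_2(\R^{d_\nu})$, with uniformly bounded constants.
\item Suppose that a family of pairs of functions satisfies an $L^2(w)$ inequality for every $w\in A_2^*$, with a constant controlled by that of $w$. Then it satisfies the corresponding $L^p(w)$ and $L^p(w;\ell^q)$ inequalities for all $1<p,q<\infty$ and $w\in A_p^*$.
\end{itemize}

For each $\nu$, let $(K_t^\nu)_{t>0}$ be a family of operators on $\R^{d_\nu}$ of one of the two forms
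\begin{equation}\label{eq:families}
\frac1{|tB|}\int_{tB}g(x+y)\,dy
\qquad\text{or}\qquad
\int_{|y|>t}\frac{\Omega(y/|y|)}{|y|^{d_\nu}}\,g(x-y)\,dy.
\end{equation}
Here $B$ is the unit ball or the cube $[0,1]^{d_\nu}$, and $\Omega$ is a $C^1$ function on the sphere with mean zero. For $t\in(0,\infty)^N$ put $K_t=K_{t_1}^1\otimes\dots\otimes K_{t_N}^N$.

\begin{Theorem}\label{thm:tensor}
Let $2<r<\infty$, $1<p<\infty$ and $w\in A_p^*$. Then
\[
\big\|V^r(K_tf:t\in(0,\infty)^N)\big\|_{L^p(w)}\lesssim\|f\|_{L^p(w)}.
\]
The corresponding inequality for sequences of functions holds in $L^p(w;\ell^q)$ for $1<q<\infty$.
\end{Theorem}

By transference we obtain the ergodic theorem announced in the introduction.

\begin{Corollary}\label{cor:ergodic}
Let $T_1,\dots,T_N$ be commuting measure-preserving transformations of a $\sigma$-finite measure space. For $n\in\{1,2,\dots\}^N$ let
\[
\mathsf A_nf=\frac1{n_1\cdots n_N}\sum_{m_1=0}^{n_1-1}\cdots\sum_{m_N=0}^{n_N-1}f\circ T_1^{m_1}\cdots T_N^{m_N}.
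\]
If $2<r<\infty$ and $1<p<\infty$, then $\|V^r(\mathsf A_nf:n\in\{1,2,\dots\}^N)\|_{L^p}\le C_{N,p,r}\|f\|_{L^p}$.
\end{Corollary}

As in the one-parameter theory \cite{JKRW,JSW}, we compare each family with a dyadic martingale. We first record two properties of $V^r$.

\begin{Lemma}\label{lem:step}
\textup{(a)} Let $\cJ$ be a partition of $(0,\infty)$ into intervals $[a,b)$. Suppose that $F(t,t')=G_J(t')$ for $t\in J\in\cJ$. Then
\[
V^r(F)\le2\Big(\sum_{J\in\cJ}V^r(G_J)^r\Big)^{\frac1r},
\]
where $V^r(G_J)=|G_J|$ if there are no variables $t'$.

\textup{(b)} If $F\colon\Z^N\to\C$ and $\widetilde F(k,k')=F(-k,k')$, then $V^r(\widetilde F)\le2V^r(F)$.
\end{Lemma}

\begin{proof}
(a) Consider disjoint boxes $(s,t]\times R'$, and discard those for which $s$ and $t$ lie in the same $J$. The remaining increments are $\Delta_{R'}G_{J(t)}-\Delta_{R'}G_{J(s)}$, where $J(t)$ is the interval containing $t$ and the second term is absent if $s=-\infty$. Fix $J=[a,b)$. If $J(t)=J$, then $a\in(s,t]$, so the boxes $R'$ that occur in this way are disjoint. If $J(s)=J$, then $b\in(s,t]$, with the same conclusion. Minkowski's inequality gives the claim.

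(b) We may restrict the indices to $\{-L,\dots,L\}$. Consider disjoint boxes for $\widetilde F$. A box $(-t,-s]\times R'$ with $t$ finite has increment $-\Delta_{(s,t]\times R'}F$. A box $(-\infty,-s]\times R'$ has increment
\[
\Delta_{(-\infty,L]\times R'}F-\Delta_{(s,L]\times R'}F.
\]
The boxes $(s,t]\times R'$ and $(s,L]\times R'$ together form one disjoint family, and the boxes $(-\infty,L]\times R'$ form another.
\end{proof}

For the next lemma we work in a single factor and omit the index $\nu$. Let $U=\lim_{t\to0}K_t$, which is the identity or a singular integral. Let $\mathsf E_k$ be the conditional expectation onto the dyadic cubes of side $2^k$.

For $m\ge0$, let $\cJ_{m,k}$ be the partition of $[2^k,2^{k+1})$ into $2^m$ equal half-open intervals, and let $\cJ_m=\bigcup_k\cJ_{m,k}$. Denote by $a(J)$ the left end of $J$. For $m\ge1$, denote by $\widehat J$ the interval of $\cJ_{m-1}$ containing $J\in\cJ_m$. Define
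\[
S_J=K_{2^k}-\mathsf E_kU\quad(J\in\cJ_{0,k}),
\qquad
S_J=K_{a(J)}-K_{a(\widehat J)}\quad(J\in\cJ_m,\ m\ge1).
\]
For every dyadic rational $t>0$ we have the finite telescoping sum
\begin{equation}\label{eq:expand}
K_t=\mathsf E_{\lfloor\log_2t\rfloor}U+\sum_{m\ge0}\sum_{J\in\cJ_m}\one_J(t)\,S_J.
\end{equation}
The following estimate is proved by the method of Duoandikoetxea and Rubio de Francia \cite{DR}.

\begin{Lemma}\label{lem:square}
Let $w\in A_2$. There are $C,\delta>0$, depending only on the family $K_t$ and on an upper bound for $[w]_{A_2}$, such that
\[
\sum_{J\in\cJ_m}\|S_Jg\|_{L^2(w)}^2\le C\,2^{-2\delta m}\|g\|_{L^2(w)}^2,\qquad m\ge0.
\]
\end{Lemma}

\begin{proof}
Let $Q_n$, $n\in\Z$, be smooth self-adjoint Littlewood--Paley operators with frequencies $|\xi|\approx2^{-n}$ and $\sum_nQ_n^2=I$. Put $G_{m,k}g=(\sum_{J\in\cJ_{m,k}}|S_Jg|^2)^{1/2}$. We claim that
\begin{equation}\label{eq:L2}
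\|G_{m,k}Q_ng\|_{L^2}\lesssim2^{-(m+|k-n|)/4}\|g\|_{L^2}.
\end{equation}

In each case of \eqref{eq:families} we have $t\,\partial_tK_tg=\mu_t*g$. Here $\mu_t$ is the dilate of a finite, compactly supported measure $\mu$ of total mass zero, so $|\widehat\mu(\xi)|\lesssim\min\{1,|\xi|\}$. Also, the gradient of the kernel of $K_1$ is a finite measure, so the multiplier of $K_t$ is $O(|t\xi|^{-1})$.

Let $m\ge1$ and $z=2^k|\xi|$. By these two bounds, the multiplier of $S_J$ for $J\in\cJ_{m,k}$ is $\lesssim\min\{2^{-m}z,2^{-m},z^{-1}\}$. Its $\ell^2$ norm over the $2^m$ intervals is therefore $\lesssim2^{-m/4}\min\{z,z^{-1}\}^{1/4}$. Plancherel's theorem gives \eqref{eq:L2}.

Let $m=0$. If $n\ge k$, the operators $(K_{2^k}-U)Q_n$ and $(I-\mathsf E_k)UQ_n$ have norm $\lesssim2^{k-n}$. For the first this follows from the bound on $\widehat\mu$, and for the second from Poincar\'e's inequality. If $n<k$, then $\|K_{2^k}Q_n\|\lesssim2^{n-k}$ and
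\[
\|\mathsf E_kUQ_n\|\lesssim\|\mathsf E_kQ_n\|=\|Q_n\mathsf E_k\|\lesssim2^{(n-k)/2}.
\]
The last bound holds because the kernel of $Q_n$ has mean zero and every function $h=\mathsf E_kg$ satisfies $\|h(\cdot-y)-h\|_{L^2}^2\lesssim2^{-k}|y|\,\|h\|_{L^2}^2$. This proves \eqref{eq:L2}.

Next, the operators $G_{m,k}Q_n$ are uniformly bounded on $L^2(v)$ for each $v\in A_2$. For $m=0$ this follows from the classical weighted bounds for $K_{2^k}$, $\mathsf E_k$, $U$ and $Q_n$. For $m\ge1$ we have
\[
G_{m,k}g\le\sum_{J\in\cJ_{m,k}}|S_Jg|\le\int_{2^k}^{2^{k+1}}|\mu_t|*|g|\,\frac{dt}t.
\]
The measure $\int_1^2|\mu_t|\,dt/t$ has a bounded density with compact support. Hence the right-hand side is controlled by the Hardy--Littlewood maximal function of $g$.

Choose $\varepsilon>0$ with $w^{1+\varepsilon}\in A_2$. We interpolate with change of measure \cite{SW} between $L^2$ and $L^2(w^{1+\varepsilon})$, for the linear operator $g\mapsto\{S_JQ_ng\}_{J\in\cJ_{m,k}}$. It follows that $G_{m,k}Q_n$ has norm $\lesssim2^{-\delta(m+|k-n|)}$ on $L^2(w)$ for some $\delta>0$. Finally, by Young's inequality and the weighted Littlewood--Paley inequality,
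\[
\sum_k\|G_{m,k}g\|_{L^2(w)}^2
\lesssim\sum_k\Big(\sum_n2^{-\delta(m+|k-n|)}\|Q_ng\|_{L^2(w)}\Big)^2
\lesssim2^{-2\delta m}\|g\|_{L^2(w)}^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:tensor}}

Assume first that $p=2$ and $f\in C_c^\infty(\R^d)$. Then $K_tf(x)$ is continuous in $t$, so we may restrict the coordinates of $t$ to dyadic rationals.

The dyadic filtrations in the different factors commute. They satisfy hypotheses (i) and (ii) of Theorem \ref{thm:general} with $p=2$ and $w\in A_2^*$. This follows from Fubini's theorem and the one-parameter weighted bounds for the dyadic maximal and square functions. We use Lemma \ref{lem:step}(b) to account for the fact that $\mathsf E_k$ becomes coarser as $k$ grows. Thus, for every $\Gamma\subset\{1,\dots,N\}$,
\begin{equation}\label{eq:dyadic}
\Big\|V^r\Big(\prod_{\nu\notin\Gamma}\mathsf E_{k_\nu}^\nu g:\ k_\nu\in\Z,\ \nu\notin\Gamma\Big)\Big\|_{L^2(w)}\lesssim\|g\|_{L^2(w)}.
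\end{equation}
The monotone substitution $k_\nu=\lfloor\log_2t_\nu\rfloor$ does not increase the variation.

Insert \eqref{eq:expand} in each factor of $K_t$. Then $K_tf$ is the sum, over $\Gamma\subset\{1,\dots,N\}$ and $m=(m_\nu)_{\nu\in\Gamma}$ with $m_\nu\ge0$, of
\[
F_{\Gamma,m}(t)=\sum_{J\in\prod_{\nu\in\Gamma}\cJ_{m_\nu}}\ \prod_{\nu\in\Gamma}\one_{J_\nu}(t_\nu)\prod_{\nu\notin\Gamma}\mathsf E_{\lfloor\log_2t_\nu\rfloor}^\nu\,g_J,
\qquad
g_J=\prod_{\nu\in\Gamma}S_{J_\nu}^\nu\prod_{\nu\notin\Gamma}U^\nu f.
\]
Apply Lemma \ref{lem:step}(a) in each of the variables $t_\nu$, $\nu\in\Gamma$, and bound the $\ell^r$ norm by the $\ell^2$ norm. Then use \eqref{eq:dyadic}, followed by Lemma \ref{lem:square} or the weighted bound for $U^\nu$ in one factor at a time. We obtain
\[
\|V^r(F_{\Gamma,m})\|_{L^2(w)}^2\lesssim\sum_J\|g_J\|_{L^2(w)}^2\lesssim2^{-2\delta\sum_\nu m_\nu}\|f\|_{L^2(w)}^2.
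\]
Taking square roots and summing over $\Gamma$ and $m$ proves the case $p=2$.

Extrapolation gives both assertions of the theorem for functions in $C_c^\infty(\R^d)$. For fixed $t$ and $x$, the kernel defining $K_tf(x)$ is dominated by a multiple of the strong maximal function of the indicator of a unit cube. It therefore belongs to $L^{p'}(w^{1-p'})$, and $f\mapsto K_tf(x)$ is continuous on $L^p(w)$. The general case follows by density and Fatou's lemma. \qed

\subsection{Proof of Corollary \ref{cor:ergodic}}

Take $d_\nu=1$ and $K_t^\nu g(x)=t^{-1}\int_0^tg(x+y)\,dy$ for all $\nu$. Given $\phi\in\ell^p(\Z^N)$, let $a_n\phi(z)$ be the average of $\phi(z+m)$ over $0\le m_\nu<n_\nu$, and put
\[
h=4^N\sum_{z\in\Z^N}\phi(z)\,\one_{z+[\frac12,\frac34]^N}.
\]
If $x\in z+[0,\frac14]^N$ and $n$ has positive integer coordinates, then $K_nh(x)=a_n\phi(z)$. Theorem \ref{thm:tensor} with $w=1$ therefore gives $\|V^r(a_n\phi)\|_{\ell^p}\lesssim\|\phi\|_{\ell^p}$.

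We finish with Calder\'on's transference argument \cite{Cal}. Restrict $n$ to $\{1,\dots,L\}^N$, and let $P$ be a positive integer. Write $T^z=T_1^{z_1}\cdots T_N^{z_N}$. Define $\phi_x(z)=f(T^zx)$ for $z\in[0,P+L)^N$, and $\phi_x(z)=0$ otherwise. For $z\in[0,P)^N$ we have $\mathsf A_nf(T^zx)=a_n\phi_x(z)$. Applying the discrete inequality to $\phi_x$ and integrating in $x$, we get
\[
P^N\big\|V^r(\mathsf A_nf:n\in\{1,\dots,L\}^N)\big\|_{L^p}^p\lesssim(P+L)^N\|f\|_{L^p}^p.
\]
Let $P\to\infty$ and then $L\to\infty$. \qed

\end{document}
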